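\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rough}[theorem]{Rough Classification}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Symplectic ball packings of products of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which finite collections of balls embed symplectically in a product of closed surfaces, in any dimension and for any areas, provided that some factor is not a sphere. The volume and the areas of the spherical factors are the only obstructions. This extends theorems of Biran, Latschev--McDuff--Schlenk and Entov--Verbitsky, and it gives the Gromov width of every product of closed surfaces. The embeddings come from presenting the product as a flat bundle, once for each factor of positive genus, with a monodromy adapted to the balls.

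We also treat products with a linear torus, and almost all flat principal torus bundles over a surface of positive genus.
\end{abstract}

\section{Introduction}

We carry the solution of the ball packing problem, due to Biran \cite{Bi1} for ruled surfaces and to Latschev--McDuff--Schlenk \cite{LMS} and Entov--Verbitsky \cite{EV} for tori, over to products of any number of surfaces. The problem asks when closed balls
$B^{2n}(c)=\{\pi|z|^2\le c\}\subset\C^n$
of given \emph{capacities} $c$ have disjoint symplectic embeddings in a given $2n$-manifold. The \emph{Gromov width} is the supremum of the capacities of the single balls which embed.

A product of surfaces of positive genus contains no holomorphic spheres, so one expects volume to be the only obstruction. Yet, to our knowledge, even the Gromov width of a product of three genus two surfaces of equal area has remained unknown. The method of \cite{Bi1} needs Seiberg--Witten theory, and hence dimension four. That of \cite{EV} needs complex structures with no proper subvariety of positive dimension through a general point, whereas a product of curves is covered by copies of its factors. Our main result implies the following.

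\begin{theorem}\label{width}
Let $S_1,\dots,S_n$ be closed connected symplectic surfaces of areas $a_1,\dots,a_n$. Let $a$ be the least area of a spherical factor, with $a=\infty$ if there is none. The Gromov width of $S_1\times\dots\times S_n$ is
\[
\min\bigl\{a,\ (n!\,a_1\cdots a_n)^{1/n}\bigr\}.
\]
\end{theorem}

For $n$ surfaces of positive genus and area one the width is therefore $(n!)^{1/n}$. The ball provided by the evident polydisc has capacity one, and fills only $1/n!$ of the volume.

We start from an idea of Pelayo \cite{Pe}. When a torus $T$ acts on $M$ with symplectic orbits, he shows that the symplectic orthogonals of the orbits form a flat connection, and he rebuilds $M$ from its monodromy as $\widetilde{M/T}\times_{\pi_1^{\rm orb}}T$. For a free action with a surface as quotient he then removes the monodromy by subtracting a closed one-form, which identifies $M$ smoothly with $M/T\times T$.

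We run this argument backwards, with Hamiltonian diffeomorphisms of a fiber $F$ in place of translations of $T$. The identification is then symplectic. So if $S$ has a handle, we may view $F\times S$ as a flat bundle with any Hamiltonian monodromy along one loop of the handle. A domain which is far too long in the direction of $S$ can wind around this loop, as long as the monodromy keeps its sheets apart. Doing so for each factor in turn leads to the following; the precise version is Theorem \ref{main}.

\begin{rough}
In a product of closed surfaces, not all of them spheres, finitely many balls can be packed exactly when their total volume is less than that of the product and each capacity is less than the area of every spherical factor.
\end{rough}

The difficulty is that the central slices of a large ball have more volume than the fiber. We cut the ball into a \emph{core}, whose slices fit on average, and a \emph{tail}. The core is embedded by induction, using the handles of the fiber, and the tail is wound around the handle of the base. The inductive statement controls the embedding along the cut and allows parameters, so that the two parts can be joined.

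Section 2 sets up the flat model. Section 3 constructs the monodromy. Section 4 treats one handle and then several. Section 5 contains the main theorem and its corollaries.

The work nearest to ours is the preprint of OpenAI \cite{OA}, which proves the conjecture of Siegel--Yao \cite{SY} on packings of a ball. It packs balls in a toric bundle over a surface with one handle, assuming that every slice of every ball fits in the fiber. Theorem \ref{layers} below is an explicit variant of its packing lemma. The rearrangement operators, their realization by Hamiltonian maps, and the discounted fixed point in Section 3 are also taken from it; we include proofs because we need parameters. The new ingredients are the estimate in Lemma \ref{estimate}, which does without the hypothesis of \cite{OA} that there is spare room at the outer faces, and the induction in Theorem \ref{induction}.

Other related contributions are the following. The packing problem goes back to Gromov \cite{Gr} and McDuff--Polterovich \cite{MP}. Biran \cite{Bi2} and Buse--Hind \cite{BH} filled closed rational manifolds by many small balls. Traynor \cite{Tr} and Schlenk \cite{Sch} developed explicit packings. Jiang \cite{Ji} and Schlenk \cite{Sch} estimated the width of products of two surfaces. Guth \cite{Gu}, building on an example of Polterovich, used a handle to evade non-squeezing. In dimension four, our treatment of the core parallels the inflation of Li--Usher \cite{LU} along surfaces of negative square.

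\section{Global model}

Throughout, $p_i=\pi|z_i|^2$ on $\C^m$, $|p|=\sum p_i$, and $\iota_{X_H}\omega=-dH$. Volume is $\int\omega^n/n!$. Hamiltonians may depend on time.

A \emph{family} is indexed by $\lambda$ in a compact convex subset $\Lambda$ of a Euclidean space. Smooth families are defined on a neighborhood of $\Lambda$; the open domains of the maps in a family may vary with $\lambda$. The hypotheses in Section 4 are strict inequalities, so we may always enlarge $\Lambda$ slightly. Constants called $\eps,\delta,\eta$ do not depend on $\lambda$.

\subsection{Split maps}

\begin{definition}
Let $s\in(0,\infty)^l$, $l\ge0$, and let $Y,Y'$ be manifolds. Write $C_i$ for the subset $\{p_i\ge s_i\}$ of $\C^l\times Y$ or of $\C^l\times Y'$. A subset or a function is \emph{$s$-split}, or just \emph{split}, if for each $i$ it does not depend on $z_i$ within $C_i$. A map $\phi$ from a split set $U\subset\C^l\times Y$ to $\C^l\times Y'$ is \emph{split} if for each $i$ we have $\phi^{-1}(C_i)=U\cap C_i$, and on this set $\phi$ is the product of the identity in $z_i$ and a map in the other variables.
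\end{definition}

\begin{remark}\label{splitrem}
Composites of split maps are split, and split maps preserve the functions $\max(p_i,s_i)$. The flow of a split Hamiltonian is split, and hence is complete if $Y$ is compact.

Put $\bar p_i=\min(p_i,s_i)$. We use the smooth approximations $\tilde p_i=s_i\chi(p_i/s_i)$, where $\chi\colon[0,\infty)\to[0,1]$ is smooth, equals $1$ on $[1,\infty)$, and is as close as we wish to $\min(\cdot,1)$. Smooth functions of $(\lambda,\tilde p)$ are split, and they approximate uniformly any continuous function of $(\lambda,\bar p)$.
\end{remark}

\subsection{Discs in the plane}

The following is standard, cf.\ \cite{Tr,Sch,OA}.

\begin{lemma}\label{discs}
{\rm i)} Let $D$ be $\C$ or a centered open disc. Let $E_1(y),\dots,E_\nu(y)\subset D$ be smooth families of embedded closed discs, each in the interior of the next, with constant areas $a_j$. There is a smooth family of Hamiltonians, supported in a fixed compact subset of $D$, whose time-one maps take $\{p\le a_j\}$ onto $E_j(y)$ for all $j$.

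{\rm ii)} For $R,\eps>0$ there is a symplectic embedding $e=(x,\theta)$ of $\{p\le R\}$ in $((0,\infty)\times(0,1),\,dx\wedge d\theta)$ with $x<p+\eps$.
\end{lemma}

\begin{proof}
For one parameter $y_0$, the Schoenflies theorem and Moser's argument give a compactly supported area preserving map with these images. It is Hamiltonian because the group of such maps is connected. Now move along the segment from $y_0$ to $y$. The enclosed areas are constant, so the contraction of the area form with the velocity of each boundary circle is exact on that circle. Extend the primitives to disjoint collars, smoothly in $y$. This proves i).

For ii), apply i) to nested rounded rectangles $E_j\subset(0,(j+1)\eps/3)\times(0,1)$ of area $j\eps/3$.
\end{proof}

\subsection{A flat connection over a handle}

\begin{lemma}\label{gauge}
Let $\psi_x\colon(U,\omega_U)\to(F,\omega_F)$ be symplectic embeddings and $H_x$ functions on $U$, both smooth in $x\in I\subset\R$, such that
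$\omega_F(\partial_x\psi_x,\,d\psi_x(\cdot))=-dH_x$. Then
\[
(y,x,\theta)\mapsto(\psi_x(y),\,x,\,\theta+H_x(y))
\]
is a symplectic embedding of $U\times I\times\R/\Z$ in $F\times I\times\R/\Z$, where the last two factors carry $dx\wedge d\theta$.
\end{lemma}

\begin{proof}
The map is injective. It pulls $\omega_F$ back to $\omega_U-dx\wedge dH_x$, and $dx\wedge d\theta$ back to $dx\wedge d\theta+dx\wedge dH_x$.
\end{proof}

For the rest of the section $F=\C^l\times N$ with $N$ a closed symplectic manifold, $S$ is a closed connected surface of positive genus and area $A$, and $q$ is the time-one map of a split Hamiltonian on $F$. Let $\T=\R/A\Z\times\R/\Z$. The flat bundle over $\T$ with monodromy $(q,{\rm id})$ is the quotient of $F\times\R\times\R/\Z$ by
\[
\tau(y,x,\theta)=(q(y),\,x+A,\,\theta).
\]

\begin{prop}\label{model}
There is a split symplectic covering $\Pi\colon F\times\R\times\R/\Z\to F\times\T$ whose fibers are the orbits of $\tau$. It preserves $x$ modulo $A$, and it preserves $\theta$ when $x$ is within $A/4$ of $A\Z$.
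\end{prop}

\begin{proof}
Reversing and reparametrizing time gives a split Hamiltonian $G_x$ which is $A$-periodic in $x$, vanishes within $A/4$ of $A\Z$, and has flow $g_x$ with $g_A=q^{-1}$. Then $g_{x+A}\circ q=g_x$. Apply Lemma \ref{gauge} with $\psi_x=g_x$ and $H_x=G_x\circ g_x$. The resulting symplectomorphism conjugates $\tau$ to the translation $x\mapsto x+A$. Compose it with the projection to $F\times\T$.
\end{proof}

For a continuous function $h\ge0$ on $F$ put $U(h)=\{(y,z)\in F\times\C\mid \pi|z|^2<h(y)\}$.

\begin{theorem}\label{layers}
Let $K_1,\dots,K_{r+1}$ be smooth split functions on $F$. Let $h_1,\dots,h_r\ge0$ be continuous split functions, with $h_\alpha$ invariant under the flow of $K_\alpha$. Suppose that for some $\eps>0$
\begin{equation}\label{ineq}
K_\alpha+h_\alpha+\eps\le K_{\alpha+1}\quad(1\le\alpha\le r),\qquad K_{r+1}\circ q\le K_1+A.
\end{equation}
Then the $U(h_\alpha)$ have split symplectic embeddings in $F\times S$ with disjoint images. The same holds for families.
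\end{theorem}

\begin{proof}
The $h_\alpha$ are bounded, say by $R$. Take $e$ from Lemma \ref{discs}\,ii), and follow ${\rm id}\times e$ by
\[
(y,x,\theta)\mapsto(\phi_{K_\alpha}^{-\theta}(y),\,x+K_\alpha(y),\,\theta),\qquad 0<\theta<1,
\]
where $\phi^t_K$ is the flow of $K$. This map is symplectic by the computation in Lemma \ref{gauge}, and it preserves $K_\alpha$ and $h_\alpha$. So $U(h_\alpha)$ is embedded in the layer $\{K_\alpha(y)<x<K_{\alpha+1}(y)\}$. These layers are disjoint, and they lie in $Z=\{K_1(y)<x<K_{r+1}(y)\}$.

If $x>K_1(y)$, then $x+A>K_{r+1}(q(y))\ge K_1(q(y))$. By induction $\tau^j(Z)\cap Z=\emptyset$ for all $j\ge1$, so $\Pi$ is injective on $Z$.

On the image of $e$ the coordinate $\theta$ stays in a compact subset of $(0,1)$. By Proposition \ref{model}, our embeddings in $F\times\T$ therefore miss $F\times O$ for a fixed small open disc $O$ about $(0,0)$. The one-holed torus $\T\setminus O$ has area less than $A$, so by Moser's theorem it embeds symplectically in $S$. Every map we used is split and depends smoothly on the data.
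\end{proof}

\section{Monodromy}

In this section $s\in(0,\infty)^m$, $d>0$, $t_\alpha\ge0$ and $c_\alpha$, $1\le\alpha\le r$, are smooth families with $c_\alpha-t_\alpha<d$. We put
\[
\Delta=\{p\mid 0\le p_i\le s_i,\ |p|\le d\},\qquad
h_\alpha(p)=\max(t_\alpha,\,c_\alpha-|p|),\qquad h=\sum_\alpha h_\alpha,
\]
and write $\av{\cdot}$ for the Lebesgue mean over $\Delta$. \emph{We assume that $\av h<A$ on $\Lambda$.} Functions of $p$ are viewed as functions on $\C^m$ by substituting $\bar p$, and $\sigma=|\bar p|$. Our goal is to solve (\ref{ineq}) on $\C^m$.

\subsection{Rearrangements}

Fix $j$ and write $p=(p',p_j)$. The slice of $\Delta$ over $p'$ is $[0,L]$, where $L=\min(s_j,\,d-|p'|)$.

\begin{definition}[\cite{OA}]
For a continuous convex function $f$ on $\Delta$ let
\[
R_jf(p',p_j)=\min_{0\le b\le L-p_j}\ \max\{f(p',b),\,f(p',b+p_j)\},
\]
and let $R=R_m\cdots R_1$.
\end{definition}

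The \emph{$i$-slopes} of $f$ are its difference quotients in the direction of the $i$th coordinate.

\begin{lemma}\label{props}
{\rm i)} $R_j$ takes continuous families of convex functions to continuous families of convex functions. It preserves order and commutes with the addition of constants.

{\rm ii)} $R_jf$ and $f$ have the same distribution for Lebesgue measure on $\Delta$.

{\rm iii)} If all slopes of $f$ lie in $[-r,B]$, $B\ge0$, then all slopes of $Rf$ lie in $[0,B+mr]$.
\end{lemma}

\begin{proof}
i) Continuity follows on writing $b=\xi(L-p_j)$ with $\xi\in[0,1]$. The function being minimized is convex on the convex set of admissible pairs $(p,b)$, so $R_jf$ is convex. The rest is clear.

ii) $R_jf(p',p_j)\le t$ exactly when the interval $\{f(p',\cdot)\le t\}$ is nonempty and has length at least $p_j$.

iii) By the last description the $j$-slopes of $R_jf$ are nonnegative. They are at most $\max(B,r)$, as one sees by lengthening a minimizing interval.

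Let $i\ne j$, $t>0$ and $p,\,p+te_i\in\Delta$. A number $b$ which is admissible at $p+te_i$ is admissible at $p$. Hence any lower bound for the $i$-slopes of $f$ holds for those of $R_jf$. If $b$ is admissible at $p$, then $\max(b-t,0)$ is admissible at $p+te_i$. Move the two endpoints first in the direction $-e_j$ and then in the direction $e_i$. This raises the values of $f$ by at most $(r+B)t$, so the $i$-slopes of $R_jf$ are at most $B+r$. Now apply $R_1,\dots,R_m$ in turn.
\end{proof}

\subsection{The estimate}

We use a theorem of Efron \cite{Ef}. If $\xi_1,\dots,\xi_m$ are independent real random variables with log-concave densities, and $g$ is bounded and nondecreasing in each variable, then the expectation of $g(\xi)$ given $\sum\xi_i=t$ is nondecreasing in $t$.

Take $\xi_i$ uniform on $[0,s_i]$. A continuous function $g$ on $\Delta$ which is nondecreasing in each variable remains so when extended by its maximum. So its mean over $\Delta\cap\{|p|=t\}$ is nondecreasing in $t$. Chebyshev's inequality for oppositely monotone functions of $t$ then gives
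\begin{equation}\label{corr}
\av{g\,\varphi(|p|)}\le\av g\,\av{\varphi(|p|)}\qquad\text{for every nonincreasing }\varphi .
\end{equation}

\begin{lemma}\label{estimate}
There are $\eps_0>0$ and a continuous family of convex functions $K$ on $\Delta$ such that $R(K+h)\le K+A-2\eps_0$.
\end{lemma}

\begin{proof}
The function $h$ is convex, with slopes in $[-r,0]$. Let $0<\kappa<1$. By Lemma \ref{props}, the map $K\mapsto R(\kappa K+h)$ is a contraction in the uniform norm, and it preserves the closed set of continuous families of convex functions with slopes in $[0,\,mr/(1-\kappa)]$. Let $K$ be its fixed point in this set.

For $\beta>0$, Lemma \ref{props}\,ii), inequality (\ref{corr}) and Jensen's inequality give
\[
\av{e^{\beta K}}=\av{e^{\beta\kappa K}e^{\beta h}}
\le\av{e^{\beta\kappa K}}\av{e^{\beta h}}
\le\av{e^{\beta K}}^\kappa\av{e^{\beta h}} .
\]
Shrink $\Delta$ by the factor $1-\kappa$ towards a maximum point of $K$. The $\ell^1$-diameter of $\Delta$ is at most $2d$, so $K\ge\max K-2mrd$ on the shrunken copy. Hence
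$\av{e^{\beta K}}\ge(1-\kappa)^m e^{\beta(\max K-2mrd)}$.
The two inequalities yield
\[
(1-\kappa)\max K\le\frac1\beta\log\av{e^{\beta h}}
+(1-\kappa)\Bigl(2mrd+\frac m\beta\log\frac1{1-\kappa}\Bigr).
\]
As $\beta\to0$ the first term tends to $\av h<A$, uniformly on $\Lambda$. Choose $\beta$ small and then $\kappa$ close to $1$, so that $(1-\kappa)\max K\le A-2\eps_0$ on $\Lambda$ for some $\eps_0>0$. Then $K+h\le\kappa K+h+A-2\eps_0$, and we apply $R$.
\end{proof}

\subsection{Realization by Hamiltonian maps}

The next two lemmas follow \cite[Sec.~2]{OA}.

\begin{lemma}\label{planar}
Let $f_y$ be a continuous family of convex functions on $[0,1]$, with rearrangements $Rf_y$, and let $\eps>0$. There is a smooth family of Hamiltonians $B_t(y,z)$, supported in a fixed compact subset of $\{p<1\}\subset\C$, whose time-one maps $g_y$ satisfy
$f_y\circ p\circ g_y\le Rf_y\circ p+\eps$ on $\{p\le1\}$.
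\end{lemma}

\begin{proof}
Choose $\nu$ so that each $Rf_y$ varies by less than $\eps/4$ on intervals of length $1/\nu$. For $1\le j<\nu$ let $a_j=j/\nu$ and $b_j=(j+\frac12)/\nu$. We want closed intervals $J_j(y)\subset(0,1)$ of length $b_j$, each in the interior of the next, with $f_y<Rf_y(a_j)+\eps/2$ on $J_j(y)$.

For one $y$, take nested intervals of these lengths in the sets $\{f_y\le Rf_y(b_j)\}$, and move their centers the same small fraction of the way to $\frac12$. The requirements are open, and convex in the centers, so a partition of unity gives centers which are smooth in $y$.

In the coordinates $(p,\theta)\in(0,1)^2$, $\theta=\arg z/2\pi$, the rectangles $J_j(y)\times\{|\theta-\frac12|\le a_j/2b_j\}$ are strictly nested and have area $a_j$. Round them, keeping the areas, so slightly that they stay nested and $f_y\circ p<Rf_y(a_j)+\eps/2$ still holds on them. Apply Lemma \ref{discs}\,i). If $a_j-1/\nu\le p(z)\le a_j$, then $g_y(z)$ lies in the $j$th rectangle and the inequality follows. If $p(z)\ge a_{\nu-1}$, it follows from $f_y\le Rf_y(1)$.
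\end{proof}

\begin{lemma}\label{realize}
Let $f$ be a continuous family of convex functions on $\Delta$, let $1\le j\le m$, and let $\eps>0$. There are $\eta>0$ and a smooth family of split Hamiltonians on $\C^m$, vanishing on $\{\sigma\ge d-\eta\}$, whose time-one maps satisfy $f\circ q_j\le R_jf+\eps$ on $\{\sigma\le d\}$.
\end{lemma}

\begin{proof}
Let $Y=\Lambda\times[0,1]^{m-1}$. For $y=(\lambda,(y_i)_{i\ne j})\in Y$ let $\rho(y)$ be the point $p'=(s_iy_i)_{i\ne j}$, rescaled to $|p'|=d$ if $|p'|>d$. Let $L(y)$ be the length of the slice over $\rho(y)$. Lemma \ref{planar}, applied to $f_y(v)=f(\rho(y),L(y)v)$ with error $\eps/2$, gives $B_t$.

Let $\delta>0$. Choose a smooth $\ell$ on $Y$ with $L-2\delta<\ell<L-\delta$. Let $\zeta$ be a smooth function of $\ell$, with values in $[0,1]$, which is $0$ for $\ell\le\delta$ and $1$ for $\ell\ge2\delta$. A point of $\Lambda\times\C^m$ determines $y=(\lambda,(\bar p_i/s_i))$ and $\tilde y=(\lambda,(\tilde p_i/s_i))$. Take $\tilde p$ so close to $\bar p$ that $\rho$ and $L$ differ by less than $\delta/2$ at $y$ and $\tilde y$. With $\ell$ and $\zeta$ evaluated at $\tilde y$, put
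\[
G_t=\zeta\,\ell\,B_{\zeta t}\bigl(\tilde y,\ z_j/\sqrt\ell\,\bigr),
\]
and $G_t=0$ where $\ell\le\delta$. This Hamiltonian vanishes unless $p_j<\ell<L(y)-\delta/2$. So it vanishes on $C_j$ and on $\{\sigma\ge d-\delta/2\}$, and it is split. Its flow preserves $p_i$ for $i\ne j$.

Consider a point with $\sigma\le d$. If $\ell\ge2\delta$ and $p_j\le\ell$, then $q_j$ moves $z_j$ by $g_{\tilde y}$, rescaled to the disc of area $\ell$. The inequality of Lemma \ref{planar} is then the required one, with error $\eps/2$, at points of $\Delta$ within $3\delta$ of the required points. Otherwise $\bar p_j$ is within $5\delta$ of the endpoint $L(y)$ both before and after applying $q_j$. At that endpoint $f\le R_jf$, since there $R_jf$ is the maximum of $f$ on the slice. In both cases uniform continuity of $f$ and $R_jf$ gives the claim for small $\delta$.
\end{proof}

\subsection{Existence statement}

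\begin{prop}\label{monodromy}
There are $\eps,\eta>0$, smooth families of split functions $K_1,\dots,K_{r+1}$ of $p_1,\dots,p_m$, and a smooth family of split Hamiltonians $G$ with time-one maps $q$, such that {\rm(\ref{ineq})} holds on $\C^m$. On $\{\sigma\ge d-\eta\}$ we have $G=0$, and each $K_\alpha$ and $h_\alpha$ depends only on $\lambda$.
\end{prop}

\begin{proof}
Take $K$ and $\eps_0$ from Lemma \ref{estimate}. Put $f_0=K+h$ and $f_j=R_jf_{j-1}$. Lemma \ref{realize} gives $q_j$ with $f_{j-1}\circ q_j\le f_j+\eps_0/2m$. Let $q=q_1\circ\dots\circ q_m$, and let $G$ be the concatenation of the Hamiltonians. Replace $K$ by a smooth function of $(\lambda,\tilde p)$ within $\eps_0/4$ of it. Then on $\{\sigma\le d\}$
\begin{equation}\label{super}
(K+h)\circ q\le K+A-\eps_0 .
\end{equation}

Choose $\eta$ so that $G=0$ and $h_\alpha=t_\alpha$ on $\{\sigma\ge d-3\eta\}$. On this set (\ref{super}) reads $\sum t_\alpha\le A-\eps_0$, whatever $K$ is. This is true because $\sum t_\alpha\le\av h$, and taking means in Lemma \ref{estimate} gives $\av h\le A-2\eps_0$. Multiply $K$ by a smooth function of $(\lambda,\tilde p)$ which is $1$ on $\{\sigma\le d-3\eta\}$ and $0$ on $\{\sigma\ge d-\eta\}$. Now (\ref{super}) holds on all of $\C^m$.

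Let $\eps=\eps_0/2r$. Choose smooth functions $\tilde h_\alpha$ of $(\lambda,\tilde p)$, depending only on $\lambda$ where $\sigma\ge d-\eta$, with $h_\alpha+\eps\le\tilde h_\alpha\le h_\alpha+2\eps$. Put $K_\alpha=K+\tilde h_1+\dots+\tilde h_{\alpha-1}$.
\end{proof}

\section{Split embeddings}

For $s\in(0,\infty)^l$, $k\ge1$ and $c\in\R$ we define, on $\C^l\times\C^k$,
\[
\sigma_s=\sum_{i\le l}\min(p_i,s_i)+\sum_{i>l}p_i,\qquad X_k(s,c)=\{\sigma_s<c\}.
\]
The open set $X_k(s,c)$ is split, and it is star-shaped or empty. It is the open ball of capacity $c$ if $c\le s_i$ for all $i$. The volume of its part where $p_i\le s_i$ for all $i\le l$, divided by $s_1\cdots s_l$, is
\[
v_k(s,c)=\frac1{k!}\int_{[0,1]^l}\Bigl(c-\sum s_iu_i\Bigr)_+^k\,du .
\]
This function is convex in $(s,c)$, and for $t\ge0$ it satisfies
\begin{equation}\label{vol}
v_k((s,t),c)=\int_0^1v_k(s,c-tu)\,du,\qquad
v_{k+1}(s,c)=t\,v_k((s,t),c)+v_{k+1}(s,c-t).
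\end{equation}
The last two summands account for the core and the tail.

\subsection{One handle}

\begin{lemma}\label{one}
Let $N$ be a closed symplectic $2k$-manifold, $k\ge1$, let $d>0$, and let $\psi\colon X_k(s,d)\to F=\C^l\times N$ be a split symplectic embedding. Let $t_\alpha>0$ and $c_\alpha-t_\alpha<d$. Define $h_\alpha$ to be $\max(t_\alpha,\,c_\alpha-\sigma_s\circ\psi^{-1})$ on the image of $\psi$, and $t_\alpha$ elsewhere. Let $S$ be a closed connected surface of positive genus and area $A$. If
\[
\sum_{\alpha=1}^r\Bigl(t_\alpha+\frac{v_{k+1}(s,c_\alpha-t_\alpha)}{v_k(s,d)}\Bigr)<A,
\]
then the $U(h_\alpha)$ have split symplectic embeddings in $F\times S$ with disjoint images. The same holds for families.
\end{lemma}

\begin{proof}
Append to $s$ a further $k$ entries larger than $d$, and use Section 3 with $m=l+k$. Then $\{\sigma<d\}=X_k(s,d)$, on which $\sigma=\sigma_s$, and the displayed sum is $\av h$. So Proposition \ref{monodromy} applies.

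Since $\psi$ preserves $\max(p_i,s_i)$ for $i\le l$, it is proper on $\{\sigma_s\le d-\eta\}$, also jointly with $\lambda$. We may therefore push $G$ and the $K_\alpha$ forward by $\psi$, and extend them by their constant values. This gives smooth split functions on $F$ which still satisfy (\ref{ineq}). The flow of $K_\alpha$ preserves each $p_i\circ\psi^{-1}$, and hence $h_\alpha$. Apply Theorem \ref{layers}.
\end{proof}

\subsection{Several handles}

\begin{theorem}\label{induction}
Let $N$ be a product of $k\ge1$ closed connected surfaces of positive genus. Let $l\ge0$, $r\ge1$, and let $\Lambda$ be a compact convex subset of the open convex set
\[
\Bigl\{(s,c_1,\dots,c_r)\in(0,\infty)^{l+r}\ \Big|\ \sum_\alpha v_k(s,c_\alpha)<{\rm vol}\,N\Bigr\}.
\]
There are $s$-split symplectic embeddings $X_k(s,c_\alpha)\to\C^l\times N$, $1\le\alpha\le r$, with disjoint images, which depend smoothly on the point of $\Lambda$.
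\end{theorem}

\begin{proof}
We induct on $k$, for all $l$ and $r$ at once.

Let $k=1$. In Section 3 take $m=l$, $t_\alpha=0$, and $d$ larger than $\sum s_i$ and all $c_\alpha$. Then $U(h_\alpha)=X_1(s,c_\alpha)$ and $\av h=\sum v_1(s,c_\alpha)$. The claim follows from Proposition \ref{monodromy} and Theorem \ref{layers}, with $F=\C^l$.

Assume the theorem for $N$, which has $k$ factors and volume $V$. We prove it for $N\times S$, where $S$ has area $A$. Put $F=\C^l\times N$. Write the points of $\C^{l+k}\times\C$ as $(y,z)$, and let $x=\pi|z|^2$, $\theta=\arg z/2\pi$.

\medskip\noindent
{\bf Step 1. Where to cut.}
Choose $W<V$ such that $\sum v_{k+1}(s,c_\alpha)<AW$ on $\Lambda$. Define $d^0>0$ by $v_k(s,d^0)=W$. By (\ref{vol}), $v_k((s,t),c_\alpha)$ decreases strictly to $0$ as $t$ runs from $0$ to $\infty$. Let $t^0_\alpha$ be the least $t\ge0$ at which it is at most $W$. Both $d^0$ and $t^0_\alpha$ are continuous on $\Lambda$.

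We have $v_k(s,c_\alpha-t^0_\alpha)\le v_k((s,t^0_\alpha),c_\alpha)\le W$, so $c_\alpha-t_\alpha^0\le d^0$. Whether or not $t^0_\alpha=0$, we also have $t^0_\alpha\,v_k((s,t^0_\alpha),c_\alpha)=t^0_\alpha W$. Hence, by (\ref{vol}),
\[
\sum_\alpha\Bigl(t^0_\alpha+\frac{v_{k+1}(s,c_\alpha-t^0_\alpha)}{v_k(s,d^0)}\Bigr)
=\frac1W\sum_\alpha v_{k+1}(s,c_\alpha)<A .
\]
Take smooth functions $t_\alpha>t_\alpha^0$ and $d>d^0$ sufficiently close to these, and a sufficiently small $\delta>0$. Then $c_\alpha-t_\alpha<d$, and
\begin{gather}
v_k((s,t_\alpha),c_\alpha)<V,\qquad v_k((s,\delta),d+\delta)<V,\label{ends}\\
\sum_\alpha\Bigl(t_\alpha+\delta+\frac{v_{k+1}(s,c_\alpha-t_\alpha-\delta)}{v_k(s,d)}\Bigr)<A.\label{budget}
\end{gather}

\noindent
{\bf Step 2. The cores.}
Let $\Lambda'$ be the convex hull of all the points $((s,t_\alpha),c_\alpha)$ and $((s,\delta),d+\delta)$, as $\alpha$ and the point of $\Lambda$ vary. By (\ref{ends}) and the convexity of $v_k$, the inductive hypothesis applies to $\Lambda'$, with $r=1$ and with $z$ as the $(l+1)$st split variable. It gives a smooth family of $(s,t)$-split embeddings
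\[
\Phi_{s,t,c}\colon X_k((s,t),c)=\{\sigma_s(y)+\min(x,t)<c\}\longrightarrow F\times\C .
\]
Each sends $\{x<t\}$ into $\{x<t\}$. On $\{x\ge t\}$ it equals $\psi_{s,t,c}\times{\rm id}$, where
\[
\psi_{s,t,c}\colon X_k(s,c-t)\to F
\]
is a smooth family of $s$-split symplectic embeddings. Put
\[
\psi=\psi_{s,\delta,d+\delta}\colon X_k(s,d)\to F .
\]
This embedding does not depend on $\alpha$.

Let $(t,c)$ run along the segment from $(t_\alpha,c_\alpha)$ to $(\delta,d+\delta)$, with $s$ fixed. Along it $c-t$ increases from $c_\alpha-t_\alpha$ to $d$. By restriction we obtain an isotopy of split embeddings of $X_k(s,c_\alpha-t_\alpha)$, from $\psi_{s,t_\alpha,c_\alpha}$ to the restriction of $\psi$. Parametrize it as $\psi^\alpha_x$, $x\ge t_\alpha$, so that it is stationary near $x=t_\alpha$ and equals $\psi$ for $x\ge t_\alpha+\delta/2$.

\medskip\noindent
{\bf Step 3. Joining each core to its tail.}
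The one-form $\omega_F(\partial_x\psi^\alpha_x,\,d\psi^\alpha_x(\cdot))$ is closed, since the $\psi^\alpha_x$ are symplectic. Its domain is star-shaped, so it equals $-dH_x$ for a unique function with $H_x(0)=0$. Where the isotopy is stationary, $H_x=0$. On $C_i$, $i\le l$, the isotopy is the identity in $z_i$, so $dH_x$ vanishes in the $z_i$-directions. Thus $H_x$ is split. (If $c_\alpha\le t_\alpha$ the domain is empty, and there is nothing to define.)

Note that $X_{k+1}(s,c_\alpha)=\{\sigma_s(y)+x<c_\alpha\}$ lies in $X_k((s,t_\alpha),c_\alpha)$. Define on it
\[
\Phi_\alpha(y,z)=
\begin{cases}
\Phi_{s,t_\alpha,c_\alpha}(y,z),& x\le t_\alpha,\\
\bigl(\psi^\alpha_x(y),\ e^{2\pi iH_x(y)}z\bigr),& x\ge t_\alpha .
\end{cases}
\]
The two formulas agree for $x\ge t_\alpha$ near $t_\alpha$. The second is a symplectic embedding by Lemma \ref{gauge}. It preserves $x$, while the first sends $\{x<t_\alpha\}$ into $\{x<t_\alpha\}$. So $\Phi_\alpha$ is an $s$-split symplectic embedding in $F\times\C$, smooth in the parameters.

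\medskip\noindent
{\bf Step 4. Winding the tails.}
Let $h_\alpha$ be $\max(t_\alpha+\delta,\,c_\alpha-\sigma_s\circ\psi^{-1})$ on the image of $\psi$, and $t_\alpha+\delta$ elsewhere. The map $\Phi_\alpha$ sends points with $x<t_\alpha+\delta$ to points with $x<t_\alpha+\delta$. It sends any other point $(y,z)$ to $(\psi(y),z)$, and there $x<c_\alpha-\sigma_s(y)$. Hence the image of $\Phi_\alpha$ lies in $U(h_\alpha)$.

By (\ref{budget}), Lemma \ref{one} applies with $t_\alpha+\delta$ in place of $t_\alpha$. It gives disjoint split embeddings of the $U(h_\alpha)$ in $F\times S$, smooth in the parameters. We compose them with the $\Phi_\alpha$.
\end{proof}

\section{The classification}

\subsection{Classification statement}

An embedding of a closed ball means an embedding of a neighborhood of it.

\begin{theorem}\label{main}
Let $S_1,\dots,S_n$ be closed connected symplectic surfaces of areas $a_1,\dots,a_n$, at least one of which has positive genus. The balls $B^{2n}(c_1),\dots,B^{2n}(c_r)$ have symplectic embeddings in $S_1\times\dots\times S_n$ with disjoint images if and only if
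\begin{itemize}
\item[{\rm 1)}] $c_1^n+\dots+c_r^n<n!\,a_1\cdots a_n$, and
\item[{\rm 2)}] $c_\alpha<a_i$ for every $\alpha$ and every $i$ such that $S_i$ is a sphere.
\end{itemize}
In particular, volume is the only obstruction when no factor is a sphere.
\end{theorem}

\subsection{Proof of Theorem \ref{main}}

{\bf Necessity.} Disjoint embeddings extend to slightly larger balls, so comparison of volumes gives 1). Condition 2) follows from the non-squeezing theorem \cite{Gr} in its general form \cite{Lu}: if $S^2$ has area $a$ and $N$ is any closed symplectic manifold, then the Gromov width of $S^2\times N$ is at most $a$.

\medskip\noindent
{\bf Sufficiency.} Let $S_1,\dots,S_l$ be the spheres, and put $s=(a_1,\dots,a_l)$. Let $N$ be the product of the other $k=n-l\ge1$ factors. Choose $c'_\alpha>c_\alpha$ which still satisfy 1) and 2). By 2), $X_k(s,c'_\alpha)$ is the open ball of capacity $c'_\alpha$, and it misses every $C_i$. By 1),
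\[
\sum_\alpha v_k(s,c'_\alpha)=\sum_\alpha\frac{(c'_\alpha)^n}{n!\,a_1\cdots a_l}<{\rm vol}\,N .
\]
Theorem \ref{induction} embeds these balls disjointly in $\C^l\times N$. The embeddings are split, so their images also miss every $C_i$. They therefore lie in $\prod_{i\le l}\{p_i<a_i\}\times N$, and the open disc $\{p_i<a_i\}$ is symplectomorphic to $S_i$ minus a point. \qed

\subsection{Corollaries of Theorem \ref{main}}

Theorem \ref{width} is the case $r=1$, unless all the factors are spheres. In that case the width is $\min a_i$, by non-squeezing and the inclusion of a ball in a polydisc, and this agrees with the formula.

A packing by closed balls persists under small changes of the symplectic form, by Moser's argument on a neighborhood of the balls. This gives two further consequences.

\begin{cor}\label{torus}
Let $T=\R^{2m}/\Z^{2m}$, $m\ge1$, carry any constant symplectic form, and let $P$ be a product of closed surfaces of positive genus. Volume is the only obstruction to packing $T\times P$ by finitely many balls.
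\end{cor}

\begin{proof}
If the form is proportional to a rational one, then $T$ is a product of $2$-tori \cite[Sec.~2]{LMS}. Otherwise, by Ratner's theorem as applied in \cite{EV}, its ${\rm SL}(2m,\Z)$-orbit is dense among the constant forms with the same volume form. A given packing exists for a product form on $T$, hence for all nearby forms, and hence for a point of this orbit.
\end{proof}

\begin{cor}
Let $T$ be as above, and let $S$ be a closed symplectic surface of genus $g\ge1$. For $\mu\in{\rm Hom}(\pi_1S,T)=T^{2g}$ let $M_\mu=\widetilde S\times_{\pi_1S}T$ be the flat bundle with monodromy $\mu$, with the form induced by the product form. For almost every $\mu$, volume is the only obstruction to packing $M_\mu$ by finitely many balls.
\end{cor}

\begin{proof}
The volume of $M_\mu$ does not depend on $\mu$. Fix balls of smaller total volume. They embed when $\mu$ is trivial, by Corollary \ref{torus}. A nearby $\mu$ is given by the periods of a small closed one-form on $S$ with values in the Lie algebra of $T$. A primitive of this form on $\widetilde S$ identifies $M_\mu$ with $S\times T$, carrying a form close to the product form. So the balls embed for all $\mu$ near the trivial one.

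By the classification in \cite{Pe}, $M_\mu$ depends up to symplectomorphism only on the ${\rm Sp}(2g,\Z)$-orbit of $\mu$. This group acts ergodically on $T^{2g}$, since it contains a hyperbolic matrix. So the balls embed for almost every $\mu$. It remains to intersect over the countably many collections of balls with rational capacities.
\end{proof}

\end{document}
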